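\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{note}[thm]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}

\title[Prescribed umbilics]{Prescribed umbilics of convex surfaces and asymptotically constant graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every nonempty closed subset of the sphere is the umbilic set of a smooth closed convex surface, whose directions of maximal curvature stay within $\pi/4+\epsilon$ of any given line field on the complement. A similar result holds for asymptotically constant graphs, and the constant $\pi/4$ is sharp. Together with Hamburger's theorem, the construction shows that Carath\'eodory's conjecture holds in a Denjoy--Carleman class precisely when the class is quasianalytic. We also prescribe the umbilics of any closed surface by a $\cC^1$-small perturbation. In particular, convex surfaces with exactly one umbilic are dense among all closed convex surfaces.
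\end{abstract}

\maketitle

\section{Introduction}

Carath\'eodory's conjecture predicts at least two \emph{umbilics}, or points with equal principal curvatures, on each sufficiently smooth closed convex surface in $\R^3$. Ghomi and Howard \cite[Thm.~1.1]{GH} showed that the complement of an umbilic in such a surface may be mapped, with its principal directions, onto the graph of an \emph{asymptotically constant} function $f\colon\R^2\to\R$. This means that $f$ has a limit at infinity and $\|\nabla f(z)\|=o(1/|z|)$. Recently Alp\"oge \cite{alpoge}, crediting J.-P. Smith, announced a $\cC^\infty$ counterexample to the conjecture, and Ando and Umehara \cite{AU} gave a simpler one. These works exhibit convex surfaces with a single umbilic, and germs with an isolated umbilic of any index greater than one. Here we determine all the umbilic sets and homotopy classes of principal line fields which can occur, and the regularity at which the conjecture begins to fail.

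To state the results, let $1=m_0\le m_1\le\cdots$ be a sequence with $m_k^2\le m_{k-1}m_{k+1}$ and $\sup_k(m_{k+1}/m_k)^{1/k}<\infty$. The corresponding \emph{Denjoy--Carleman class} $\D$ consists of the $\cC^\infty$ functions whose derivatives of order $k$ are bounded, on each compact set, by $C^{k+1}k!\,m_k$ for some $C$. It contains the analytic functions, and is closed under differentiation, composition, and taking inverse mappings \cite[Sec.~4]{BM}. So we may speak of surfaces of class $\D$. The class is \emph{quasianalytic} if
$$
\sum_{k\ge1}(k!\,m_k)^{-1/k}=\infty .
$$
By the Denjoy--Carleman theorem \cite[Thm.~19.11]{rudin}, this holds exactly when germs of class $\D$ are determined by their Taylor series. All line fields below are continuous.

\begin{thm}\label{thm:1}
Let $K\subset\Sp^2$ be a nonempty closed set, $L$ a line field on $\Sp^2\setminus K$, $\D$ a nonquasianalytic class, and $\epsilon>0$. Then there exists a positively curved closed convex surface $M$ of class $\D$, as $\cC^\infty$-close to $\Sp^2$ as desired, with the following properties. The point of $M$ with outward normal $p$ is an umbilic if and only if $p\in K$. For all other $p$, the surface is analytic near that point, and its direction of maximal curvature there makes an angle less than $\pi/4+\epsilon$ with $L(p)$.
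\end{thm}

Two line fields which are nowhere orthogonal are homotopic. So every homotopy class of line fields on $\Sp^2\setminus K$ is realized by principal directions. In particular, the Poincar\'e--Hopf formula is the only restriction on the positions and indices of finitely many umbilics. The angle cannot always be made $\le\pi/4$; see Note \ref{note:sharp}. For graphs we have the following counterpart, in which $K$ may be empty.

\begin{thm}\label{thm:2}
Let $K\subset\R^2$ be closed, $L$ a line field on $\R^2\setminus K$, $\D$ a nonquasianalytic class, and $\epsilon>0$. Then there exists a Schwartz function $f\colon\R^2\to\R$ of class $\D$, with $\|\nabla f\|<\epsilon$, such that the umbilics of $\graph(f)$ are precisely the points over $K$. Elsewhere, the projection into $\R^2$ of the direction of maximal curvature makes an angle less than $\pi/4+\epsilon$ with $L$.
\end{thm}

When $K$ is a point, Theorem \ref{thm:1} gives counterexamples to Carath\'eodory's conjecture in every Gevrey class of order greater than one, and in still smaller classes. The next result shows that this range of classes is optimal. Its implication (i)$\Rightarrow$(ii) rests on Hamburger's theorem for analytic surfaces, which is used nowhere else in the paper.

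\begin{thm}\label{thm:3}
For a Denjoy--Carleman class $\D$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\D$ is quasianalytic.
\item[(ii)] Isolated umbilics on surfaces of class $\D$ have index at most one.
\item[(iii)] Closed convex surfaces of class $\D$ have at least two umbilics.
\end{enumerate}
\end{thm}

The closed surfaces in \cite{alpoge,AU}, like those of Theorem \ref{thm:1}, are nearly round. Our last result removes this restriction. By a \emph{closed surface} we mean a compact connected embedded surface without boundary.

\begin{thm}\label{thm:4}
Let $\Sigma\subset\R^3$ be a $\cC^\infty$ closed surface with principal curvatures $k_1\le k_2$. Let $K\subset\Sigma$ be finite, $L$ a line field on $\Sigma\setminus K$, and $\epsilon>0$. Then there exists a $\cC^\infty$ embedding $X\colon\Sigma\to\R^3$, $\epsilon$-close to the inclusion in the $\cC^1$ norm, whose umbilic set is $K$, whose directions of maximal curvature form a line field homotopic to $L$, and whose principal curvatures at each $p\in\Sigma$ lie in $[k_1(p)-\epsilon,\,k_2(p)+\epsilon]$. In particular, every closed convex surface is a Hausdorff limit of $\cC^\infty$ positively curved convex surfaces with exactly one umbilic.
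\end{thm}

The examples in \cite{alpoge,AU} are obtained by damping a doubly periodic function whose trace-free Hessian never vanishes, in a single conformal coordinate. We borrow that type of function, the idea of damping it, and the use of support functions. The new step is to cut the periodic pattern into compactly supported blocks which may be superimposed at varying scales and orientations without creating umbilics (Section \ref{sec:blocks}). Damping and smoothing the sum yields Theorems \ref{thm:1} and \ref{thm:2} (Section \ref{sec:smooth}). Theorem \ref{thm:3} then follows with the aid of a \L ojasiewicz inequality, while Theorem \ref{thm:4} is proved by first making the surface nearly umbilical along a net of curvature lines (Section \ref{sec:appl}). Some examples are collected in Section \ref{sec:ex}.

The analytic case of the conjecture, and of the index bound (ii) attributed to Loewner, is due to Hamburger \cite{hamburger}; see Ivanov \cite{ivanov} for a later proof and \cite{GH} for the history. Gutierrez, Mercuri, and S\'anchez-Bringas \cite{GMS} reduced the case of smooth umbilics of \L ojasiewicz type to the analytic one, and we follow their idea in proving (i)$\Rightarrow$(ii). Surfaces which are free of umbilics away from one singular point were found by Bates \cite{bates} and in \cite{GH}, and Ando, Fujiyama, and Umehara \cite{AFU} constructed $\cC^1$ umbilics of arbitrarily large index. Homotopy classes of principal directions were studied by Ghomi and Kossowski \cite{GK} by means of the $h$-principle. Our creases are in the spirit of Gromov's convex integration \cite{gromov}, and our coverings and Gaussian smoothing are adapted from Whitney \cite{whitney}.

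\section{Creases and Periodic Patterns:\\ The Basic Construction}\label{sec:blocks}

The aim of this section is to construct a function whose Hessian has distinct eigenvalues, and controlled eigenlines, in the complement of $K$. Throughout, $\Sigma\subset\R^3$ is either the plane $\R^2\times\{0\}$ or a $\cC^\infty$ closed surface. It is oriented by a unit normal $\nu$, which points outward in the closed case, and $S:=d\nu$ is its shape operator. We write $\nabla$ and $\Hess$ for the gradient and Hessian on $\Sigma$, and $\partial^k$ for the derivatives of order $k$ in $\R^3$. Symmetric forms are identified with operators.

For a symmetric form $A$ on $T_p\Sigma$ and a line $L\subset T_p\Sigma$, choose a positive orthonormal basis $e_1,e_2$ with $e_1\in L$, and set
\begin{equation}\label{eq:bracket}
A[L]:=A(e_1,e_1)-A(e_2,e_2)+2iA(e_1,e_2)=(\lambda_2-\lambda_1)e^{2i\alpha}.
\end{equation}
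Here $\lambda_1\le\lambda_2$ are the eigenvalues of $A$, and $\alpha$ is the angle from $L$ to the eigenline of $\lambda_2$. Note that $|A[L]|\le2\|A\|$. In $\R^2$, with $L$ the $x$-axis, we write
$$
Df:=\Hess f\,[L]=f_{xx}-f_{yy}+2if_{xy}.
$$
Let $\Omega(\alpha):=\{re^{i\theta}: r\ge0,\ |\theta|\le\alpha\}$ for $\alpha<\pi$, and fix $\gamma\in(0,\pi/18]$. We will use two elementary facts.
\begin{enumerate}
\item[(A)] If $\tau,\omega\in\Omega(\alpha)$ have arguments in $[-\alpha,\alpha]$ which differ by at most $2\pi/3$, then $\tau+\omega\in\Omega(\alpha)$ and $|\tau+\omega|\ge|\omega|/2$.
\item[(B)] If $\zeta\in\Omega(\alpha)$ and $|\zeta'-\zeta|\le|\zeta|\sin\gamma$, then $\zeta'\in\Omega(\alpha+\gamma)$ and $|\zeta'|\ge|\zeta|/2$.
\end{enumerate}
Also fix a smooth function $\beta\colon\R\to[0,1]$ which is supported in $[-1,1]$ and equals $1$ near $0$. The first lemma puts a crease along a curve.

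\begin{lem}\label{lem:crease}
Let $x$ be a smooth function on an open set $O\subset\Sigma$, let $c\in\cC_c^\infty(O)$, and $\eta>0$. Then there exist $v\in\cC^\infty_c(O)$ and a smooth function $\psi\colon O\to[0,1]$, equal to $1$ near $\{x=0\}$, such that
$$
|v|+\|\nabla v\|\le\eta,\qquad \|\Hess v-c\,\psi\,dx\otimes dx\|\le\eta .
$$
\end{lem}

\begin{proof}
Let $g''(t)=\beta(t/\delta)$ and $g(0)=g'(0)=0$. Then $|g'|\le\delta$ and $|g(t)|\le\delta|t|$. Set $v:=c\,g(x)$ and $\psi:=\beta(x/\delta)$. Every term of $v$, $\nabla v$, and $\Hess v-c\psi\,dx\otimes dx$ is a fixed compactly supported tensor times $g(x)$ or $g'(x)$. So it suffices to take $\delta$ small.
\end{proof}

Next we cut off a periodic pattern, and place a strong crease wherever the cutoff takes place.

\begin{lem}\label{lem:block}
There is a constant $C_0\ge1$, depending only on $\gamma$, with the following property. For all $T,\eta>0$ there exist a smooth function $G\colon\R^2\to\R$ supported in $\{|z|<2\}$, and continuous functions $t\colon\R^2\to[0,\infty)$ and $w\colon\R^2\to\Omega(\pi/2+\gamma)$, such that
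$$
|DG-t-w|\le\eta,\qquad |w|\le C_0 .
$$
Furthermore, if $t(z)<T$, then either $|w(z)|\ge1$, or else $w(z)=0$ and $|z|>1$.
\end{lem}

\begin{proof}
\textbf{(I)} We begin with a variant of the periodic functions in \cite{alpoge,AU}. Let $g(x):=-\frac14\cos2x-\frac1{16}\cos4x$, and $F:=g(x)-g(y)+\lambda\cos x\cos y$. Then
$$
DF=g''(x)+g''(y)+2i\lambda\sin x\sin y .
$$
We have $g''(x)=2\cos^22x+\cos2x-1\ge-9/8$, and $g''(x)=2$ when $\sin x=0$. So $\operatorname{Re}DF\ge7/8$ wherever $\sin x\sin y=0$. By periodicity, $|\sin x\sin y|$ therefore has a positive lower bound on the closed set $\{\operatorname{Re}DF\le0\}$, which does not depend on $\lambda$. Since $\operatorname{Re}DF\ge-9/4$, it follows that $DF$ takes values in $\Omega(\pi/2+\gamma)\setminus\{0\}$ for large $\lambda$. Fix such a $\lambda$, multiply $F$ by a positive constant so that $|DF|\ge1$, and set $C_0:=\max|DF|$.

\textbf{(II)} Let $Q:=[-1,1]^2$, and let $c\ge0$ be a smooth function supported in $\{|z|<2\}$ with $c=T$ near $Q$. Apply Lemma \ref{lem:crease} to the functions $x\pm1$ with coefficient $c$, and to $y\pm1$ with coefficient $-c$. The sum $v$ of the four resulting functions may be taken to satisfy $|Dv-t|\le\eta/2$, where $t:=c\,(\psi_1+\dots+\psi_4)\ge0$. We have $t\ge T$ on an open neighborhood $W\subset\{|z|<2\}$ of $\partial Q$. Choose a smooth $\chi\colon\R^2\to[0,1]$ which is supported in $Q\cup W$ and equals $1$ on $Q$. Set
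$$
G(z):=v(z)+n^{-2}\chi(z)F(nz),\qquad w(z):=\chi(z)\,(DF)(nz).
$$
Then $DG=Dv+w+O(1/n)$, which gives the estimate for large $n$. If $t(z)<T$, then $z\notin W$. So either $z\in Q$ and $\chi(z)=1$, or $z\notin Q$ and $\chi(z)=0$.
\end{proof}

Now let $K\subset\Sigma$ be closed, $L$ a line field on $U:=\Sigma\setminus K$, and $\D$ a nonquasianalytic class. We choose the scales at which the blocks will be used. Since $m_k^{1/k}$ is nondecreasing and $\sum 1/(k\,m_k^{1/k})<\infty$, the numbers $\sigma_n:=m_{2^n}^{-1/2^n}$ are nonincreasing and, by Cauchy condensation, summable. Set $\rho_n:=\max_{0\le j\le n}2^{j-n}\sigma_j$. Then
\begin{equation}\label{eq:rho}
\sigma_n\le\rho_n\le1,\qquad \rho_n/2\le\rho_{n+1}\le\rho_n,\qquad \sum\rho_n\le2\sum\sigma_n<\infty .
\end{equation}
Put
$$
s_n:=2^{-n}\rho_n,\qquad R_n:=4\sum_{j\ge n}\rho_j .
$$
Thus $s_n/4\le s_{n+1}\le s_n/2$, and $R_n\to0$.

Let $n_0\ge2$ be a large integer. The \emph{level} of $p\in U$ is the least $n\ge n_0$ such that the set $\{q\in\Sigma:|q-p|\le R_n\}$ lies in $U\cap\{|q|\le n\}$, and any two lines of $L$ over this set make an angle $\le\gamma/2$ in $\R^3$. Every point of $U$ has a level, which tends to infinity as the point approaches $K$ or infinity. Any given compact subset of $U$ consists of points of level $n_0$, once $n_0$ is large.

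If $p$, $q$ have levels $i$ and $j\ge i+2$, then
\begin{equation}\label{eq:sep}
|p-q|>R_i-R_{j-1}=4(\rho_i+\dots+\rho_{j-2}).
\end{equation}
Otherwise the ball of radius $R_{j-1}$ about $q$ would lie in the ball of radius $R_i$ about $p$, and $q$ would have level at most $j-1$. Let $V_n\subset\R^3$ be the open $\rho_n$-neighborhood of the set of points of level $n$, and $d_n(x):=\dist(x,V_n)$. Suppose that $p$ has level $l$ and $|x-p|\le\rho_l$. Subtracting $\rho_l+\rho_n$ from the right side of \eqref{eq:sep}, we obtain
\begin{equation}\label{eq:dn}
\begin{aligned}
d_n(x)&\ge2\max(\rho_l,\rho_n)&&\text{if }|n-l|\ge2,\\
d_n(x)&\ge(n-l)\rho_n&&\text{if }n\ge l+2 .
\end{aligned}
\end{equation}
From here to the end of the proof of Lemma \ref{lem:main}, $C$ denotes constants which depend \emph{only on $\gamma$}, whereas $n_0$ may depend on all the data.

\begin{lem}\label{lem:sum}
If $n_0$ is large, there exist $v_n\in\cC_c^\infty(V_n)$, $n\ge n_0$, with $|\partial^kv_n|\le Cs_n^{-k}$ for $0\le k\le3$, such that $v:=\sum v_n$ satisfies
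$$
\Hess v\,[L]\in\Omega(\pi/2+3\gamma),\qquad |\Hess v\,[L]|\ge s_l^{-2}/4
$$
at every point of $U$, where $l$ is the level of that point.
\end{lem}

Note that by \eqref{eq:dn} only the terms with $|n-l|\le1$ contribute to $v$ near such a point.

\begin{proof}
\textbf{(I)} First we cover $U$ by open balls $B(p_j,r_j)\subset\R^3$. For $n=n_0,n_0+1,\dots$ in turn, take a maximal set of points of level $n$ which have mutual distances $\ge s_n$ and lie outside the balls chosen earlier. This set is finite, since it is bounded. Add the balls of radius $s_n$ about these points. The resulting balls cover $U$, and $|p_i-p_j|\ge\max(r_i,r_j)$ for $i\ne j$.

Let $B_j:=B(p_j,3r_j)$, and let $n_j$ be the level of $p_j$. Then $B_j\subset V_{n_j}$. If $B_i$ meets $B_j$, then $|n_i-n_j|\le1$ by \eqref{eq:sep}. So the centers of all such $B_i$ lie within $15r_j$ of $p_j$, and are at least $r_j/4$ apart. By comparing volumes, there are at most $N:=121^3$ of them, including $p_j$. Hence we may successively assign colors $c_j\in\{1,\dots,N\}$ so that intersecting balls $B_j$ have different colors.

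\textbf{(II)} Define
$$
\kappa:=\frac{\sin\gamma}4,\quad \Lambda:=\frac{16NC_0}{\kappa},\quad \Gamma:=16N\Lambda^N,\quad \eta:=\frac{\kappa}{2\Gamma},\quad T:=\frac{2\Gamma(C_0+1)}{\kappa},
$$
and let $G,t,w$ be given by Lemma \ref{lem:block}. All of these depend only on $\gamma$. For each $j$ take Cartesian coordinates $(x_1,x_2,x_3)$ centered at $p_j$, such that the $x_1$-axis is $L(p_j)$ and $(x_1,x_2)$ are positive coordinates on $T_{p_j}\Sigma$. Set
$$
G_j:=G(x_1/r_j,x_2/r_j)\,\beta(x_3/r_j),\qquad v_n:=\sum_{n_j=n}\Lambda^{c_j}G_j .
$$
Since $G_j$ is supported in $B_j$, and each point lies in at most $N$ of these balls, the bounds on $\partial^kv_n$ follow.

\textbf{(III)} Fix $p\in U$ of level $l$, and from now on consider only the indices $j$ with $p\in B_j$. Let $z_j:=(x_1(p),x_2(p))/r_j$, $t_j:=t(z_j)$, and $w_j:=w(z_j)$. The following estimates are uniform in $p$ and $j$. We have $x_3(p)=O(r_j^2)$, so the factor $\beta$ equals $1$ near $p$. The projection $T_p\Sigma\to T_{p_j}\Sigma$ is within $O(r_j)$ of an orientation preserving isometry, and it maps $L(p)$ to a line within $\gamma/2$ of the $x_1$-axis. Finally, $\Hess G_j$ differs from the restriction of $\partial^2G_j$ to $T_p\Sigma$ by $(\partial_\nu G_j)S=O(1/r_j)$. Hence, if $n_0$ is large,
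$$
r_j^2\Hess G_j\,[L(p)]=e^{i\alpha_j}(t_j+w_j)+\xi_j,\qquad |\alpha_j|\le\gamma,\quad|\xi_j|\le2\eta .
$$
Put $a_j:=\Lambda^{c_j}r_j^{-2}$ and $b:=s_l^{-2}$. The levels $n_j$ differ from $l$, and from each other, by at most one. So
$$
a_j\ge b,\qquad \sum a_j\le\Gamma b,\qquad a_i\le16a_j/\Lambda\quad\text{if }c_i<c_j .
$$
Consequently
$$
H:=\Hess v\,[L(p)]=\tau+\sum a_je^{i\alpha_j}w_j+\xi,
$$
where $\tau:=\sum a_je^{i\alpha_j}t_j\in\Omega(\gamma)$ and $|\xi|\le\kappa b$.

Suppose first that $t_j\ge T$ for some $j$. Then $|\tau|\ge\operatorname{Re}\tau\ge Tb/2$, and
$$
|H-\tau|\le\Gamma(C_0+1)b\le\kappa|\tau| .
$$
By (B), $H\in\Omega(2\gamma)$ and $|H|\ge b/4$.

Otherwise, each $w_j$ either vanishes or has modulus $\ge1$. They do not all vanish, because $|p-p_j|<r_j$, and so $|z_j|<1$, for some $j$. Among the indices with $w_j\neq0$, let $j$ be the one with the largest color, and set $\omega:=a_je^{i\alpha_j}w_j$. Then $\omega\in\Omega(\pi/2+2\gamma)$, $|\omega|\ge a_j\ge b$, and
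$$
|H-\tau-\omega|\le16NC_0a_j/\Lambda+\kappa b\le2\kappa|\omega| .
$$
Since $\pi/2+3\gamma\le2\pi/3$, fact (A) gives $\tau+\omega\in\Omega(\pi/2+2\gamma)$ and $|\tau+\omega|\ge|\omega|/2$. Now (B), applied to $\zeta=\tau+\omega$, completes the proof.
\end{proof}

\section{Damping and Smoothing:\\ Proofs of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:smooth}

The function $v$ oscillates faster and faster near $K$. We now replace it by an analytic function, and multiply by a weight which decays rapidly at $K$ but varies little across each block. Let $\Sigma$, $K$, $U$, $L$, $\D$, and $\gamma$ be as above.

\begin{lem}\label{lem:main}
There is a constant $C_\gamma$, depending only on $\gamma$, with the following property. For every compact set $E\subset U$ and $\delta>0$ there exist $u\in\cC^\infty(\Sigma)$, vanishing to infinite order on $K$, and a function $a\colon U\to(0,1]$, with $a\ge1/2$ on $E$, such that on $U$
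\begin{gather*}
\Hess u\,[L]\in\Omega(\pi/2+4\gamma),\qquad|\Hess u\,[L]|\ge a,\\
\|\Hess u\|\le C_\gamma a,\qquad |u|+\|\nabla u\|\le\delta a .
\end{gather*}
If $\Sigma$ is $\Sp^2$ or the plane, then $u$ is of class $\D$, and is analytic on $U$. In the planar case $u$ is a Schwartz function.
\end{lem}

\begin{proof}
Throughout, $p\in U$ is a point of level $l$, and $\mathbf B(p,r)$ is the closed ball of radius $r$ about $p$ in $\CC^3$. For $z=x+iy\in\CC^3$ we write $z^2:=z_1^2+z_2^2+z_3^2$, so that $|\exp(-z^2)|=\exp(|y|^2-|x|^2)$.

\textbf{(I)} First we construct the weight. Set
$$
\phi_n(z):=\rho_n^{-3}\int_{V_n}\exp\big(-(z-\xi)^2/\rho_n^2\big)\,d\xi,\qquad \phi:=\sum_{n>n_0}2^n\phi_n .
$$
Each $\phi_n$ is entire. Since $2|x-\xi|^2\ge d_n(x)^2+|x-\xi|^2$ for $\xi\in V_n$,
\begin{equation}\label{eq:phin}
|\phi_n(z)|\le C\exp\Big(\big(|y|^2-\tfrac12d_n(x)^2\big)/\rho_n^2\Big).
\end{equation}
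On $\mathbf B(p,\rho_l)$ this is at most $C$ for $n\le l+1$ by \eqref{eq:rho}, and at most $Ce^{-(n-l)^2/4}$ for $n\ge l+2$ by \eqref{eq:dn}. So the series converges uniformly there, and $|\phi|\le C2^l$. By Cauchy's estimates,
\begin{equation}\label{eq:dphi}
|\partial^k\phi|\le C2^l\rho_l^{-k}\le Cs_l^{-k}\quad\text{on }\mathbf B(p,\rho_l/2),\qquad k=1,2 .
\end{equation}
At real points all $\phi_n$ are nonnegative. Since $V_l$ contains $B(p,\rho_l)$, we have $\phi_l(p)\ge4\pi/(3e)>1$. Thus
\begin{equation}\label{eq:philow}
\phi(p)\ge0,\qquad\text{and}\qquad \phi(p)\ge2^l\quad\text{if }l>n_0 .
\end{equation}
There is a $d>0$ such that, for all large $n_0$, the points of $\Sigma$ within $2d$ of $E$ have level $n_0$, and so $d_n\ge d$ on $E$ for $n>n_0$. Also $n\rho_n$ is bounded, by \eqref{eq:rho}. Hence $\sum2^n\exp(-d^2/(2\rho_n^2))$ converges, and \eqref{eq:phin} shows that $\phi\le1/2$ on $E$ when $n_0$ is large.

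\textbf{(II)} Next we smooth $v$. Let $\Phi$ be the inverse Fourier transform of an even real $\cC^\infty$ function which is supported in the unit ball of $\R^3$ and equals $1$ at the origin. Then $\Phi$ is entire, real on $\R^3$, and has integral $1$. Integration by parts gives the Paley--Wiener estimate $|\Phi(x+iy)|\le C(1+|x|)^{-6}e^{|y|}$. Let $\lambda\ge1$ be a constant, depending only on $\gamma$, to be chosen in (III). Put $h_n:=s_n/\lambda$, and
$$
\tilde v_n(z):=h_n^{-3}\int_{\R^3}v_n(\xi)\,\Phi\Big(\frac{z-\xi}{h_n}\Big)\exp\Big(-\frac{2^n(z-\xi)^2}{\rho_n^2}\Big)d\xi,\qquad \tilde v:=\sum_{n\ge n_0}\tilde v_n .
$$

\textbf{(II.1)} Each $\tilde v_n$ is entire, and
$$
|\tilde v_n(z)|\le C\exp\Big(2^n\big(\lambda|y|\rho_n+|y|^2-d_n(x)^2\big)/\rho_n^2\Big).
$$
Let $0<\theta\le1/\lambda$ and $z\in\mathbf B(p,\theta\rho_l)$. If $|n-l|\ge2$, then $\lambda|y|$ and $\rho_n$ are both at most $d_n(x)/2$ by \eqref{eq:dn}, so the exponent is at most $-2^{n+1}$. If $|n-l|\le1$, then $|y|\le2\theta\rho_n$, so the exponent is at most $2^{l+1}(2\lambda\theta+4\theta^2)$. Hence the series converges uniformly on this ball, and
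\begin{equation}\label{eq:vcomplex}
|\tilde v|\le C\exp(12\lambda\theta\,2^l)\quad\text{on }\mathbf B(p,\theta\rho_l).
\end{equation}

\textbf{(II.2)} For real $x$ and $0\le k\le2$,
$$
\partial^k\tilde v_n(x)=\int_{\R^3}\partial^kv_n(x-h_n\xi)\,\Phi(\xi)\exp\big(-2^{-n}|\xi|^2/\lambda^2\big)\,d\xi .
$$
So the bounds of Lemma \ref{lem:sum} yield
$$
|\partial^k(\tilde v_n-v_n)|\le Cs_n^{-k}\int_{\R^3}|\Phi(\xi)|\Big(\frac{|\xi|}{\lambda}+\frac{|\xi|^2}{\lambda^2}\Big)d\xi\le\frac C\lambda s_n^{-k}.
$$
We use this for $|n-l|\le1$. For the other $n$, the function $v_n$ vanishes within $2\rho_n$ of $p$, so the Gaussian factor gives $|\partial^k\tilde v_n(p)|\le Cs_n^{-2}\exp(-2^n)$. Since $s_n\ge4^{-n}\rho_0$, these terms add up to less than $1/\lambda$ when $n_0$ is large. Therefore
\begin{equation}\label{eq:vreal}
|\partial^k(\tilde v-v)(p)|\le\frac C\lambda s_l^{-k},\qquad0\le k\le2 .
\end{equation}

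\textbf{(III)} Set $u:=0$ on $K$, and on $U$ define
$$
u:=8s_{n_0}^2e^{-\phi/\lambda}\,\tilde v,\qquad a(p):=e^{-\phi(p)/\lambda}\,(s_{n_0}/s_l)^2 .
$$
Take $n_0$ so large that $s_{n_0}\|S\|\le1$ on $\Sigma$. Then the product rule, \eqref{eq:dphi}, and \eqref{eq:vreal} show that at $p$
$$
\big\|e^{\phi/\lambda}\Hess(e^{-\phi/\lambda}\tilde v)-\Hess v\big\|\le\frac C\lambda s_l^{-2},
$$
with $C$ independent of $\lambda$. Fix $\lambda$ so that $2C/\lambda\le(\sin\gamma)/4$. Then Lemma \ref{lem:sum} and (B) give $\Hess u\,[L]\in\Omega(\pi/2+4\gamma)$ and $|\Hess u\,[L]|\ge a$. The same estimates give $\|\Hess u\|\le Ca$ and $|u|+\|\nabla u\|\le Cs_la$, and the last bound is at most $\delta a$ for large $n_0$. By (I), $a\ge e^{-1/2}>1/2$ on $E$. By \eqref{eq:philow}, $a\le1$ if $l=n_0$, while $a\le16^l\exp(-2^l/\lambda)\le1$ if $l>n_0$ and $n_0$ is large. We now fix $n_0$.

\textbf{(IV)} It remains to check the regularity of $u$. Here $C'$ denotes constants which may depend on all the data, but not on $p$ or $k$. By \eqref{eq:dphi} and \eqref{eq:philow} we may choose $\theta\le1/(48\lambda^2)$ so that $\operatorname{Re}\phi\ge2^{l-1}$ on $\mathbf B(p,\theta\rho_l)$ whenever $l>n_0$. Set $\mu:=1/(8\lambda)$. By \eqref{eq:vcomplex}, the formula for $u$ defines a holomorphic function with
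\begin{equation}\label{eq:ucomplex}
|u|\le C'\exp(-2\mu2^l)\quad\text{on }\mathbf B(p,\theta\rho_l).
\end{equation}
After enlarging $C'$ this also holds for $l=n_0$. We claim that
\begin{equation}\label{eq:mk}
\rho_l^{-k}\exp(-\mu2^l)\le(2/\mu)^km_k\qquad\text{for all }k\ge1 .
\end{equation}
Indeed, let $2^n\le k<2^{n+1}$. Then $\rho_n^{-k}\le\sigma_n^{-k}\le m_k$, which settles the case $l\le n$. For $l>n$, \eqref{eq:rho} gives $\rho_l^{-k}\le2^{(l-n)k}m_k\le(2\cdot2^l/k)^km_k$, and it remains to note that $(\mu2^l/k)^k\le\exp(\mu2^l)$.

Now \eqref{eq:ucomplex}, \eqref{eq:mk}, and Cauchy's estimates yield
\begin{equation}\label{eq:final}
|\partial^ku(p)|\le(C')^{k+1}k!\,m_k\exp(-\mu2^l).
\end{equation}
Since $l\to\infty$ as $p\to K$, all derivatives of $u|_U$ in local coordinates tend to zero at $K$. By the mean value theorem and induction on the order, $u$ is $\cC^\infty$ on $\Sigma$ and vanishes to infinite order on $K$.

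If $\Sigma$ is the plane, then \eqref{eq:final} shows that $u$ is of class $\D$, and also that it is a Schwartz function, since $l\ge|p|$. If $\Sigma=\Sp^2$, cover it by finitely many compact pieces of analytic parametrizations. These extend holomorphically, with bounded derivatives, to complex neighborhoods of those pieces. So \eqref{eq:ucomplex} holds in the local coordinates with a smaller $\theta$, and hence so does \eqref{eq:final}. In both cases $u$ is analytic on $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Apply Lemma \ref{lem:main} to $\Sigma=\Sp^2$, with $2\gamma<\epsilon$. For $t>0$ set $h:=1-tu$ and $X(p):=h(p)p+\nabla h(p)$. Then $X$ is of class $\D$, is analytic off $K$, and tends to the inclusion in the $\cC^\infty$ topology as $t\to0$. Further,
$$
dX=\Hess h+hI=hI-t\Hess u .
$$
So for small $t$, $M:=X(\Sp^2)$ is a positively curved closed convex surface, with outward normal $p$ at $X(p)$ and shape operator $(dX_p)^{-1}$. Thus $X(p)$ is an umbilic exactly when $\Hess u$ is a multiple of $I$ at $p$, that is, when $p\in K$. For these points $X(p)=p$. Elsewhere, the direction of maximal curvature is the eigenline of the larger eigenvalue of $\Hess u$. By \eqref{eq:bracket}, its angle with $L$ is at most $\pi/4+2\gamma$.
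\end{proof}

For the remaining results we use normal graphs. Let $u$ be a function on $\Sigma$ for which $|u|_1:=|u|+\|\nabla u\|$ is small, and set $X_u(p):=p+u(p)\nu(p)$. Write $dX_u=\iota P$, where $P$ is a positive symmetric operator on $T_p\Sigma$, and $\iota$ is an isometry onto the tangent plane of $X_u(\Sigma)$. Let $S_u$ be the shape operator of $X_u(\Sigma)$, transferred to $T_p\Sigma$ by $\iota$. So $S_u$ is symmetric, its eigenvalues are the principal curvatures of $X_u$, and $P^{-1}$ maps its eigenlines to the principal directions of $X_u$.

\begin{lem}\label{lem:normal}
There is a constant $C_\Sigma$ such that, at all points where $|u|_1\le1/C_\Sigma$,
$$
\|P-I\|\le C_\Sigma|u|_1,\qquad\|S_u-S+\Hess u\|\le C_\Sigma|u|_1\big(1+\|\Hess u\|\big).
$$
\end{lem}

\begin{proof}
Both $P$ and the unit normal of $X_u$ are smooth functions of $(p,u,\nabla u)$. So $S_u$ is an affine function of $\Hess u$ whose coefficients are smooth in $(p,u,\nabla u)$. At a point where $u$ and $\nabla u$ vanish we have $P=I$ and $S_u=S-\Hess u$. The estimates follow from the compactness of $\Sigma$, or the homogeneity of the plane.
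\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\Sigma$ be the plane with its downward normal, so that $X_{-f}$ parametrizes $\graph(f)$. Let $f:=u$ be given by Lemma \ref{lem:main}, with $3\gamma<\epsilon$ and $\delta<\epsilon$. The points over $K$ are umbilics, since $\Hess f=0$ there. On $U$, if $\delta$ is small, Lemma \ref{lem:normal} gives
$$
\big|S_{-f}[L]-\Hess f\,[L]\big|\le2C_\Sigma(1+C_\gamma)\delta a\le a\sin\gamma .
$$
By (B), $S_{-f}[L]$ is a nonzero element of $\Omega(\pi/2+5\gamma)$. So there are no umbilics over $U$, and the eigenline of the larger eigenvalue of $S_{-f}$ is within $\pi/4+5\gamma/2$ of $L$. For small $\delta$, the operator $P^{-1}$ turns this line by less than $\gamma/2$.
\end{proof}

\begin{note}\label{note:sharp}
The divergence argument of Ghomi and Howard \cite[Sec.~3]{GH} shows that the angle in Theorem \ref{thm:1} is optimal. Let $z=x+iy$ be the stereographic coordinate from a point $q\in\Sp^2$, and let $L$ be spanned by $\partial/\partial x$. Suppose that a $\cC^2$ positively curved closed surface $M$ has an umbilic with normal $q$, and that its direction of maximal curvature makes an angle $\le\pi/4$ with $L$ wherever it is defined. We claim that $M$ is a round sphere.

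Let $h$ be the support function of $M$ minus that of the osculating sphere at this umbilic. Then $h$ is $\cC^2$ \cite[Sec.~2.5]{schneider} and its $2$-jet vanishes at $q$. So $f:=(1+|z|^2)h$ satisfies $\|\nabla f\|=o(1/|z|)$. By Bonnet's classical formula
$$
\Hess h\,(\partial_z,\partial_z)=h_{zz}+\frac{2\bar z\,h_z}{1+|z|^2}=\frac{f_{zz}}{1+|z|^2},
$$
the assumption on the angle means that $f_{xx}-f_{yy}\le0$. This function is the divergence of $(f_x,-f_y)$, so its integral over large disks tends to zero. Hence it vanishes identically. Then $f_x\pm f_y$ is constant along the lines with direction $(1,\mp1)$, and therefore zero. So $f$ is constant and $M$ is totally umbilical.

Nor can $\pi/4$ be lowered in Theorem \ref{thm:2}. Let $K$ be empty and $L$ be horizontal. By \cite[Thm.~1.3]{GH}, every direction, and in particular $(1,1)$, is the projection of a principal direction at some point of an asymptotically constant graph. When $\|\nabla f\|<\epsilon$, the two projected principal directions are orthogonal up to $O(\epsilon^2)$. So at that point both make an angle $\pi/4+O(\epsilon^2)$ with $L$.
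\end{note}

\section{Taylor Polynomials and Lines of Curvature:\\ Proofs of Theorems \ref{thm:3} and \ref{thm:4}}\label{sec:appl}

Theorem \ref{thm:3} requires two known results. The first is Hamburger's theorem \cite{hamburger,ivanov}: an isolated umbilic of a real analytic surface in $\R^3$ has index at most one. The second is the \L ojasiewicz inequality of Bierstone and Milman \cite[Sec.~6]{BM}: if a function $g$ in a quasianalytic Denjoy--Carleman class has an isolated zero at the origin, then $|g(z)|\ge c|z|^n$ near the origin, for some $c>0$ and some integer $n$.

\begin{proof}[Proof of Theorem \ref{thm:3}]
The implication (ii)$\Rightarrow$(iii) follows from the Poincar\'e--Hopf theorem, and (iii)$\Rightarrow$(i) follows from Theorem \ref{thm:1} with $K$ a single point.

Assume (i), and write a surface of class $\D$ near an isolated umbilic as the graph of $f\in\D$ over the tangent plane. Let $W_f:=S_{-f}[L]$, where $L$ is the $x$-axis. Since
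$$
S_{-f}=\frac{P^{-1}(\Hess f)P^{-1}}{\sqrt{1+\|\nabla f\|^2}},\qquad P=(I+\nabla f\otimes\nabla f)^{1/2},
$$
$W_f$ is an analytic function of $\nabla f$ and $\Hess f$, and so is of class $\D$. By \eqref{eq:bracket}, its zeros are the umbilics, and the index of the origin is half the winding number of $W_f$. The \L ojasiewicz inequality for $|W_f|^2$ gives $|W_f|\ge c|z|^n$ near the origin, for some $c>0$ and $n$.

Let $g$ be the Taylor polynomial of $f$ of degree $n+2$. Then $W_g-W_f=O(|z|^{n+1})$, so $|W_g-W_f|<|W_f|$ on a punctured neighborhood of the origin. Hence $\graph(g)$ has an isolated umbilic with the same index. By Hamburger's theorem, this index is at most one.
\end{proof}

To prove Theorem \ref{thm:4} we must apply Lemma \ref{lem:main} with a small amplitude, in order to control the curvatures. This is possible once the surface is nearly umbilical wherever its principal directions disagree with the given line field. The next lemma arranges for that.

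\begin{lem}\label{lem:prepare}
There is an absolute constant $C_1$ with the following property. Let $\Sigma$, $K$, $L$ be as in Theorem \ref{thm:4}, and $\eta>0$. Then there exist $w\in\cC^\infty(\Sigma)$, with $|w|_1$ as small as desired, and a line field $L'$ on $\Sigma\setminus K$ homotopic to $L$, such that:
\begin{enumerate}
\item[(i)] the eigenvalues of $S_w$ lie in $[k_1-C_1\eta,\,k_2+C_1\eta]$;
\item[(ii)] $S_w[L']$ is within distance $C_1\eta$ of $[0,\infty)$;
\item[(iii)] $X_w$ is totally umbilical in a neighborhood of $K$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{(I)} Each nonumbilical point has a connected umbilic free chart whose coordinate curves are lines of curvature \cite[Sec.~3-4]{docarmo}. Cover the compact set $\{k_2-k_1\ge\eta\}$ by finitely many closed coordinate rectangles $Q_j$ in such charts. After subdividing them, we may assume that $K$ meets the interior of none of them.

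We construct a smooth function $w$, with $|w|_1$ as small as desired, and a smooth field $S'$ of symmetric operators, such that
\begin{equation}\label{eq:Sprime}
\|S-\Hess w-S'\|\le\eta .
\end{equation}
Further, $S'$ will equal $S$ near the umbilics of $\Sigma$. Elsewhere, the principal directions of $k_1$, $k_2$ will be eigenlines of $S'$, with respective eigenvalues $k_1'$, $k_2'$ such that
$$
k_1\le k_1'\le k_2'\le k_2,\qquad\text{and}\qquad k_1'=k_2'\quad\text{on each }\partial Q_j .
$$

Start with $w=0$ and $S'=S$, and treat the sides of the rectangles one at a time. A given side lies in $\{x=0\}$ for a suitably translated coordinate $x$, and $\nabla x$ is a principal direction throughout the chart. Let $\chi$ be a smooth function with values in $[0,1]$ and compact support in the chart, which equals $1$ on that side. Apply Lemma \ref{lem:crease} with
$$
c:=\pm\chi\,(k_2'-k_1')/\|\nabla x\|^2,
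$$
where the sign is positive if $\nabla x$ belongs to $k_2$, and negative if it belongs to $k_1$. Replace $w$ by $w+v$, and $S'$ by $S'-c\psi\,dx\otimes dx$. This moves one of $k_1'$, $k_2'$ toward the other, and multiplies their difference by $1-\chi\psi\in[0,1]$. So the difference now vanishes on the given side, as well as on the earlier ones. Taking the finitely many errors in Lemma \ref{lem:crease} small enough, we obtain \eqref{eq:Sprime} and the bound on $|w|_1$. Note that $\|\Hess w\|\le2\max\|S\|+\eta$, however small $|w|_1$ is made.

\textbf{(II)} Next we define $L'$. Let $O:=\bigcup Q_j\setminus\bigcup\partial Q_j$. This set is open, is disjoint from $K$, and contains the compact set $Y:=\{k_2'-k_1'\ge\eta\}$. Each component of $O$ lies in the interior of some $Q_j$. That interior is simply connected, and both $L$ and the direction $L_2$ of $k_2$ are defined on it. So there is a continuous function $\alpha\colon O\to\R$ such that rotation by $\alpha$ takes $L$ to $L_2$.

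Let $\chi$ be a continuous function with compact support in $O$ which equals $1$ on $Y$, and let $L'$ be obtained by rotating $L$ through $\chi\alpha$. Then $L'$ is homotopic to $L$. On $Y$ we have $S'[L']=k_2'-k_1'>0$, and elsewhere $|S'[L']|<\eta$.

\textbf{(III)} Finally we modify $w$ near each $p\in K$. Since $p\notin Y$, we have $\|S'(p)-k_1'(p)I\|<\eta$. Consider the sphere or plane with curvature $k_1'(p)$ which is tangent to $X_w(\Sigma)$ at $X_w(p)$. Near that point it is the normal graph of a function $w_p$, which has the same $1$-jet as $w$ at $p$. If $|w|_1$ is small, Lemma \ref{lem:normal} applied to $w_p$ shows first that $\Hess w_p(p)$ is bounded in terms of $\Sigma$, and then that $\|S-\Hess w_p-k_1'I\|\le\eta$ at $p$. By \eqref{eq:Sprime}, $\|\Hess(w_p-w)\|\le3\eta$ at $p$.

Thus, within a small distance $r$ of $p$, the derivatives of $w_p-w$ of order $k\le2$ are bounded by $4\eta r^{2-k}$. Add $\beta(\dist(p,\cdot)/r)(w_p-w)$ to $w$. This achieves (iii). It changes $|w|_1$ by as little as we wish, and $\Hess w$ by at most an absolute constant times $\eta$. Since $\Hess w$ is bounded independently of $|w|_1$, Lemma \ref{lem:normal} and \eqref{eq:Sprime} now show that $\|S_w-S'\|$ is at most an absolute constant times $\eta$. This gives (i) and (ii).
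\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
Let $w$ and $L'$ be given by Lemma \ref{lem:prepare}, with $X_w$ an embedding which is $\epsilon/2$-close to the inclusion in the $\cC^1$ norm. Set $\Sigma^*:=X_w(\Sigma)$, $K^*:=X_w(K)$, and $L^*:=\iota L'$, and let $S^*$ be the shape operator of $\Sigma^*$. Let $E\subset\Sigma^*$ be the complement of a totally umbilical open neighborhood of $K^*$. Then
$$
S^*[L^*]=\tau+\xi,\qquad\tau\ge0,\qquad|\xi|\le C_1\eta,
$$
where $\tau=\xi=0$ outside $E$.

Apply Lemma \ref{lem:main} to $\Sigma^*$, $K^*$, $L^*$, $E$, with $\gamma:=\pi/24$ and any nonquasianalytic class. Put $t:=100C_1\eta$, and let $X$ be the composition of $X_w$ with the normal graph of $-tu$ over $\Sigma^*$. For small $\delta$, this is an embedding $\epsilon$-close to the inclusion, and Lemma \ref{lem:normal} gives
\begin{equation}\label{eq:last}
\|S^*_{-tu}-S^*-t\Hess u\|\le ta/100\quad\text{on }\Sigma^*\setminus K^* .
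\end{equation}
Let $\zeta:=\tau+t\Hess u\,[L^*]$. By (A), $\zeta\in\Omega(2\pi/3)$ and $|\zeta|\ge ta/2$. Since $a\ge1/2$ on $E$, we also have $|\xi|\le ta/50$ everywhere. So
$$
\big|S^*_{-tu}[L^*]-\zeta\big|\le ta/25\le|\zeta|\sin\gamma .
$$
By (B), $S^*_{-tu}[L^*]$ is a nonzero element of $\Omega(2\pi/3+\gamma)$. Hence $X$ has no umbilics outside $K$, and the eigenline of the larger eigenvalue of $S^*_{-tu}$ is nowhere orthogonal to $L^*$. Positive operators preserve homotopy classes of line fields, since they may be joined linearly to the identity. So the direction of maximal curvature of $X$ is homotopic to $L'$, and thus to $L$. The points of $K$ remain umbilics, because $u$ vanishes to infinite order on $K^*$.

By \eqref{eq:last}, the principal curvatures of $X$ differ from those of $\Sigma^*$ by at most $t(C_\gamma+1)$. Since $C_1$ and $C_\gamma$ do not depend on $\Sigma^*$, we may choose $\eta$ at the outset so that $C_1\eta+t(C_\gamma+1)<\epsilon$. This gives the curvature bounds.

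For the last assertion, recall that every closed convex surface is a Hausdorff limit of $\cC^\infty$ positively curved ones \cite[Sec.~3.4]{schneider}. Let $\Sigma$ be one of these, $K$ a point, $L$ any line field on the disk $\Sigma\setminus K$, and $\epsilon<\min k_1$. Then $X(\Sigma)$ has one umbilic and is positively curved, so it is convex by Hadamard's theorem.
\end{proof}

\begin{note}
The $\cC^1$ norm in Theorem \ref{thm:4} cannot be replaced by the $\cC^2$ norm. An ellipsoid with distinct axes has four umbilics of index $1/2$. The winding of the principal directions along small circles around them is stable under $\cC^2$-small perturbations, so all $\cC^2$-nearby surfaces have at least four umbilics.
\end{note}

\section{Some Examples}\label{sec:ex}

\subsection{}
Identify $\Sp^2$ with $\CC\cup\{\infty\}$. Given distinct points $z_1,\dots,z_n\in\CC$ and numbers $i_1,\dots,i_n\in\frac12\mathbf Z$, let $L(z)$ be the line with inclination
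$$
\sum_j i_j\arg(z-z_j)\pmod\pi .
$$
Theorem \ref{thm:1} yields a convex surface whose only umbilics are the points $z_j$, with indices $i_j$, and $\infty$, with index $2-\sum i_j$. For instance, there is a smooth closed convex surface with exactly two umbilics, of indices $100$ and $-98$. Taking $L$ constant instead, we may let the umbilic set be any closed set containing $\infty$, such as a Cantor set or an arc of positive area.

\subsection{}
Let $f\colon\R^2\to\R$ be any $\cC^2$ function. Let $K$ consist of $\infty$ and the projections of the umbilics of $\graph(f)$, and let $L$ be the projection of its direction of maximal curvature. Theorem \ref{thm:1} gives a smooth closed convex surface $M$, an umbilic $p\in M$, and a diffeomorphism $M\setminus\{p\}\to\graph(f)$ which matches the umbilics exactly, and the principal directions up to homotopy. So, up to homotopy, the passage from convex surfaces to graphs in \cite[Thm.~1.1]{GH} may be reversed, with no assumption on $f$ at infinity.

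\subsection{}
The Gevrey class of order $s\ge1$ is given by $m_k=(k!)^{s-1}$. By Theorem \ref{thm:3}, Carath\'eodory's conjecture holds in this class only for $s=1$. To see the threshold more closely, let $b\ge0$ and
$$
m_k:=\prod_{j=1}^k\big(\log(j+2)\big)^b .
$$
Each of these classes lies in all Gevrey classes of order $s>1$, and $(k!\,m_k)^{1/k}$ is comparable to $k(\log k)^b$. So the conjectures of Carath\'eodory and Loewner hold in this class when $b\le1$, and fail when $b>1$.

\begin{thebibliography}{99}

\bibitem{alpoge} L. Alp\"oge, online announcement of smooth counterexamples to the Loewner and Carath\'eodory conjectures, crediting J.-P. Smith, 2026. The formulas are reproduced in \cite{AU}.

\bibitem{AFU} N. Ando, T. Fujiyama, and M. Umehara, \emph{$C^1$-umbilics with arbitrarily high indices}, Pacific J. Math. 288 (2017), 1--26.

\bibitem{AU} N. Ando and M. Umehara, \emph{A simple construction of smooth counterexamples to the Loewner and Carath\'eodory conjectures}, arXiv:2610.34036, 2026.

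\bibitem{bates} L. Bates, \emph{A weak counterexample to the Carath\'eodory conjecture}, Differential Geom. Appl. 15 (2001), 79--80.

\bibitem{BM} E. Bierstone and P. D. Milman, \emph{Resolution of singularities in Denjoy--Carleman classes}, Selecta Math. (N.S.) 10 (2004), 1--28.

\bibitem{docarmo} M. P. do Carmo, \emph{Differential Geometry of Curves and Surfaces}, Prentice-Hall, 1976.

\bibitem{GH} M. Ghomi and R. Howard, \emph{Normal curvatures of asymptotically constant graphs and Carath\'eodory's conjecture}, Proc. Amer. Math. Soc. 140 (2012), 4323--4335.

\bibitem{GK} M. Ghomi and M. Kossowski, \emph{$h$-principles for hypersurfaces with prescribed principal curvatures and directions}, Trans. Amer. Math. Soc. 358 (2006), 4379--4393.

\bibitem{gromov} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem{GMS} C. Gutierrez, F. Mercuri, and F. S\'anchez-Bringas, \emph{On a conjecture of Carath\'eodory: analyticity versus smoothness}, Experiment. Math. 5 (1996), 33--37.

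\bibitem{hamburger} H. Hamburger, \emph{Beweis einer Carath\'eodoryschen Vermutung}, I, Ann. of Math. 41 (1940), 63--86; II and III, Acta Math. 73 (1941), 175--228 and 229--332.

\bibitem{ivanov} V. V. Ivanov, \emph{The analytic Carath\'eodory conjecture}, Siberian Math. J. 43 (2002), 251--322.

\bibitem{rudin} W. Rudin, \emph{Real and Complex Analysis}, 3rd ed., McGraw-Hill, 1987.

\bibitem{schneider} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{whitney} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934), 63--89.

\end{thebibliography}

\end{document}
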